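\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\de}{\,\mathrm{d}}
\DeclareMathOperator{\SL}{SL}
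\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Bad}{Bad}

\begin{document}

\title{Birkhoff generic points on self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a self-affine measure on $\R^d$ which is not supported on an affine hyperplane, and view $\R^d$ as the expanding horospherical subgroup of the standard diagonal flow on $\SL_{d+1}(\R)/\SL_{d+1}(\Z)$. We show that on every horosphere, $\mu$-almost every point is Birkhoff generic for this flow. The linear parts of the defining maps are arbitrary invertible contractions, and no separation condition is imposed.

It follows that every such measure gives zero mass to the badly approximable vectors and to the Dirichlet improvable vectors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
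\tableofcontents

\section{Introduction}

\subsection{Dirichlet's theorem on self-affine sets}
For $\xi\in\R^d$, $Q\geq 1$ and $\varepsilon\in(0,1]$ consider the inequalities
\begin{equation}\label{eq:dirichlet}
|q\xi-p|_\infty\leq \varepsilon Q^{-1/d},\qquad |q|\leq \varepsilon Q
\end{equation}
in a non-zero unknown $(p,q)\in\Z^d\times\Z$. They are always solvable when $\varepsilon=1$. The vector $\xi$ is \emph{Dirichlet improvable} if for some $\varepsilon<1$ they are solvable for all large $Q$, and \emph{badly approximable} if for some $\varepsilon>0$ they are solvable for no large $Q$. Both sets of vectors are Lebesgue null. A line of work going back to a question of Mahler \cite{Mahler} on the Cantor set asks whether typical points of natural fractals behave in the same way.

Let $(f_i)_{i\in\cI}$ be a finite family of affine maps of $\R^d$ whose linear parts $A_i\in\GL_d(\R)$ satisfy $\|A_i\|<1$, and let $(p_i)_{i\in\cI}$ be a positive probability vector. The associated \emph{self-affine measure} is the unique probability measure with
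\[
\mu=\sum_{i\in\cI}p_i\,(f_i)_*\mu .
\]
We call $\mu$ \emph{non-degenerate} if its support lies in no affine hyperplane. Some condition of this kind is needed, since all points of a rational hyperplane are Dirichlet improvable.

\begin{theorem}[Approximation on self-affine sets]\label{thm:dioph}
Let $\mu$ be a non-degenerate self-affine measure on $\R^d$. Then $\mu$-almost every $\xi$ is neither badly approximable nor Dirichlet improvable. More precisely, for $\mu$-almost every $\xi$ and all $\varepsilon\in(0,1)$,
\[
\lim_{Q'\to\infty}\frac{1}{\log Q'}\int_1^{Q'}\mathbf 1\big(\eqref{eq:dirichlet}\text{ is solvable}\big)\frac{\mathrm{d}Q}{Q}=\mathcal D(\varepsilon),
\]
where $\mathcal D(\varepsilon)\in(0,1)$ is the Haar measure of the set of unimodular lattices in $\R^{d+1}$ with a non-zero point in $[-\varepsilon,\varepsilon]^{d+1}$.
\end{theorem}

As far as we know, the first assertion is new already for the Bedford--McMullen carpet generated by
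\begin{equation}\label{eq:carpet}
(\xi_1,\xi_2)\mapsto\Big(\frac{\xi_1+i}{2},\frac{\xi_2+j}{3}\Big),\qquad (i,j)\in\{(0,0),(1,1),(0,2)\}.
\end{equation}

\subsection{Expanded translates of fractal measures}
Let $G=\SL_{d+1}(\R)$, $\Gamma=\SL_{d+1}(\Z)$ and $X=G/\Gamma$, with Haar probability measure $m_X$. Put
\[
a_t=\begin{pmatrix}e^{t/(d+1)}1_d&0\\0&e^{-dt/(d+1)}\end{pmatrix},\qquad
u(\xi)=\begin{pmatrix}1_d&\xi\\0&1\end{pmatrix},
\]
so that $a_tu(\xi)a_{-t}=u(e^t\xi)$. The solvability of \eqref{eq:dirichlet} can be read off from the trajectory $a_tu(\xi)\Z^{d+1}$.

Kleinbock, Lindenstrauss and Weiss \cite{KLW} controlled the cusp excursions of these trajectories for friendly measures. Friendliness cannot give Theorem~\ref{thm:dioph}, as there are friendly measures carried by badly approximable numbers. Einsiedler, Fishman and Shapira \cite{EFS} used measure rigidity to show that almost no point of the Cantor set is badly approximable, and also treated measures invariant under hyperbolic automorphisms of the $2$-torus. Simmons and Weiss \cite{SimmonsWeiss} proved equidistribution of typical trajectories for self-similar measures by comparing them with a random walk on $X$. Effective results for self-similar measures are due to Khalil and Luethi \cite{KhalilLuethi} and, in general, to B\'enard, He and Zhang \cite{BHZ1,BHZ2}. Shao \cite{Shao} extended them to images under $C^{1+\alpha}$ local diffeomorphisms.

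The comparison with a random walk needs the flow to undo the contraction of the maps $f_i$, up to isometries. Accordingly, the theorem of Prohaska, Sert and Shi \cite{PSS} on self-affine carpets and sponges concerns a \emph{weighted} flow, with weights prescribed by the contraction ratios. For \eqref{eq:carpet} this flow is not $\{a_t\}$. The matching condition has been removed for certain rational self-similar measures by Khalil, Luethi and Weiss \cite{KhLW}, and for products of self-similar measures on the line by Aggarwal and Gorodnik \cite{AG} and Zhang \cite{Zhang}. Zhang's theorem allows different ratios in different coordinates and is the closest result to ours. Its proof uses the product structure to refine each coordinate at its own speed.

\subsection{Birkhoff genericity and the main result}
A point $y\in X$ is \emph{Birkhoff generic} if $\frac1T\int_0^T\phi(a_ty)\de t\to\int\phi\de m_X$ as $T\to\infty$ for all $\phi\in C_c(X)$. Solan and Wieser \cite{SolanWieser} proved that almost every point of a non-degenerate analytic curve in a horosphere has this property. Building on their method we prove the following.

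\begin{theorem}[Birkhoff genericity on self-affine sets]\label{thm:main}
Let $\mu$ be a non-degenerate self-affine measure on $\R^d$ and let $y_0\in X$. Then $u(\xi)y_0$ is Birkhoff generic for $\mu$-almost every $\xi$.
\end{theorem}

\begin{remark}
The matrices $A_i$ need not commute or act irreducibly, the Lyapunov exponents may have any multiplicities, and the pieces of the fractal may overlap. On the other hand, unlike \cite{BHZ2,Zhang}, we obtain no rate of convergence, and we treat only the unweighted flow.
\end{remark}

\subsection{Ingredients of the proof}
A small piece of a self-affine set is typically long and thin. After magnification it spans only a proper subspace of $\R^d$, just as a small piece of a curve spans only the tangent line. This is why a method designed for curves is relevant.

\begin{itemize}
\item \textbf{Long and short cylinders.} The central idea of \cite{SolanWieser} is to dispense with Margulis functions as follows. If a lattice vector in a representation of $G$ stays bounded on an unusually long parameter interval, then it is nearly fixed by the tangent unipotent direction. An auxiliary linear map makes such a vector short, so that quantitative non-divergence \cite{KM} rules the interval out. The other intervals obey a law of large numbers. We carry this out for cylinder sets, with the top Oseledets subspace in place of the tangent line.

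\item \textbf{Singular sets.} We keep the resulting non-divergence estimate uniform under all linear changes of coordinates in all irreducible representations. It then controls the singular sets as well as the cusp, and no separate linearization argument is needed.

\item \textbf{Unipotent invariance.} For curves, this comes from the translation invariance of Lebesgue measure, which has no counterpart here. Instead we describe limit measures by a Markov chain that records the lattice together with the shape of the current cylinder. The chain need not be uniformly expanding. We take two trajectories which approach each other, change their common future, and observe how they drift apart. This scheme comes from the low entropy method of Lindenstrauss \cite{Lindenstrauss} and the exponential drift of Benoist and Quint \cite{BQ1}, in the form developed by Eskin and Mirzakhani \cite{EM} and Eskin and Lindenstrauss \cite{EskinLindenstrauss}. The additional difficulty is that the two trajectories carry different shapes. We show that the drift in $X$ controls the difference of the shapes, and that this difference cannot cancel the drift.
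\end{itemize}

\subsection{Further research}
Two extensions are not covered by our argument.

\begin{problem}
Prove Theorem~\ref{thm:main} for all weighted flows.
\end{problem}

For unequal weights a stable displacement may commute with all the directions spanned by a small cylinder, and then there is no drift.

\begin{problem}
Does Khintchine's theorem hold for every non-degenerate self-affine measure?
\end{problem}

\subsection{Structure of the article}
Section~\ref{sec:prelim} contains estimates for polynomials on self-affine sets and facts about representations. Long cylinders are treated in \S\ref{sec:long} and short ones in \S\ref{sec:short}. Together they give non-divergence in \S\ref{sec:nondiv}. The drift argument occupies \S\ref{sec:unipotent}. Theorems~\ref{thm:main} and~\ref{thm:dioph} are deduced in \S\ref{sec:proof} and \S\ref{sec:appl}.

\section{Notation and preliminaries}\label{sec:prelim}

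We fix a non-degenerate self-affine measure $\mu$, with support $K$, and a point $y_0=g_0\Gamma$. Implicit constants may depend on these data. Translating $\mu$ and changing $y_0$ accordingly, we assume that one of the maps, say $f_1$, fixes the origin. Thus $0\in K$. Norms of vectors are Euclidean.

Let $\Omega=\cI^{\N}$, with shift $\vartheta$ and Bernoulli measure $\PP$ given by $(p_i)$. For a word $w=i_1\cdots i_n$ of length $|w|=n$ write
\[
f_w=f_{i_1}\circ\cdots\circ f_{i_n},\qquad A_w=A_{i_1}\cdots A_{i_n},\qquad K_w=f_w(K),
\]
and let $[w]\subset\Omega$ be its cylinder. The first $n$ letters of $\omega$ form the word $\omega|n$. The coding map $\pi\omega=\lim_n f_{\omega|n}(0)$ sends $\PP$ to $\mu$. Fix $0<\tau_-\leq\tau_+$ such that
\begin{equation}\label{eq:tau}
e^{-\tau_+}\|B\|\leq\|BA_i\|\leq e^{-\tau_-}\|B\|
\end{equation}
for all $i\in\cI$ and all matrices $B$ with $d$ columns.

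\subsection{Polynomials on cylinders}
For a polynomial map $P$ from $\R^d$ to a Euclidean space put $\|P\|_w=\max_{K_w}|P|$. For the empty word we write $\|P\|_K$.

\begin{lemma}\label{lem:poly}
For every $D$ there are $c\in(0,1)$ and $C,\alpha>0$ such that the following hold for all $P$ of degree at most $D$ and all words $w$.
\begin{enumerate}
\item[(a)] $\|P\|_{wi}\geq c\|P\|_w$ for all $i\in\cI$.
\item[(b)] $|P(f_w\xi)-P(f_w\xi')|\leq C\|P\|_w|\xi-\xi'|$ for all $\xi,\xi'\in K$.
\item[(c)] $\PP\big(|P(\pi\omega)|<\varepsilon\|P\|_w\ \big|\ [w]\big)\leq C\varepsilon^\alpha$ for all $\varepsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Composing $P$ with $f_w$ and with a suitable functional of norm one, we may assume that $w$ is empty and $P$ is real valued. Let $\mathcal P$ be the space of polynomials of degree at most $D$ and $\mathcal J\subset\mathcal P$ the subspace of those vanishing on $K$. The automorphism $P\mapsto P\circ f_i$ of $\mathcal P$ maps $\mathcal J$ into itself, so by finite dimensionality
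\begin{equation}\label{eq:ideal}
\mathcal J\circ f_i=\mathcal J.
\end{equation}
It therefore induces an automorphism of $\mathcal P/\mathcal J$. On this space $\|\cdot\|_K$ is a norm and the Lipschitz constant on $K$ is a seminorm. This proves (a) and (b).

By (b) there is $m=m(D)$ such that every word $w'$ has an extension by $m$ letters on whose cylinder $|P\circ\pi|\geq\frac12\|P\|_{w'}$. Apply this to the words of length $0,m,\ldots,(k-1)m$ and use (a). Outside a set of measure $(1-\min_ip_i^m)^k$ we get $|P\circ\pi|\geq\frac12c^{mk}\|P\|_K$, and (c) follows.
\end{proof}

By (c) and non-degeneracy, $\mu$ vanishes on affine hyperplanes. We fix $\kappa>0$ such that, for $D=2$ and $\varepsilon=\kappa$, the bound in (c) is less than $\frac12$.

\begin{lemma}\label{lem:unit}
If $P_1,P_2$ are affine functions and $P_1P_2$ equals a non-zero constant on $K$, then $P_1$ is constant.
\end{lemma}

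\begin{proof}
Put $P_{j,n}=P_j\circ A_1^{-n}$. Since $f_1=A_1$, \eqref{eq:ideal} shows that $P_{1,n}P_{2,n}$ equals the same constant on $K$. By the choice of $\kappa$ there is a point of $K$ at which $|P_{j,n}|\geq\kappa\|P_{j,n}\|_K$ for both $j$. As $\|P_{2,n}\|_K\geq|P_2(0)|>0$, the sequence $\|P_{1,n}\|_K$ is bounded. By non-degeneracy, the linear parts of the $P_{1,n}$ are then bounded. By \eqref{eq:tau} this forces the linear part of $P_1$ to vanish.
\end{proof}

We write $\sys(\Lambda)$ for the length of a shortest non-zero vector of a lattice $\Lambda$. Quantitative non-divergence will be used in the following form.

\begin{theorem}[\cite{KM}, {\cite[Thm.~2.2]{Kleinbock}}]\label{thm:KM}
For all $N,D$ there are $C,\alpha>0$ with the following property. Let $\psi:\R^d\to\SL_N(\R)$ be polynomial of degree at most $D$ and let $w$ be a word. Suppose that $\|\psi(\cdot)v\|_w\geq1$ for all non-zero decomposable $v\in\bigwedge^j\Z^N$, $1\leq j<N$. Then for all $\varepsilon>0$
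\[
\PP\big(\sys(\psi(\pi\omega)\Z^N)<\varepsilon\ \big|\ [w]\big)\leq C\varepsilon^\alpha .
\]
\end{theorem}

The theorem in \cite{Kleinbock} is stated for a Federer measure on a Besicovitch metric space, under the hypothesis that the functions $|\psi(\cdot)v|$ are $(C,\alpha)$-good. We apply it to $\omega\mapsto\psi(f_w\pi\omega)$ on the ultrametric space $\Omega$. The balls are the cylinders, $\PP$ is Federer, and goodness is Lemma~\ref{lem:poly}(c).

\subsection{Representations}
Every representation of $\SL_{d+1}$ defined over $\Q$ splits over $\Q$ into absolutely irreducible ones. Let $\cR$ be the countable set of non-trivial irreducible real representations of $G$, each with its $\Q$-structure. In each $V\in\cR$ fix a $\Gamma$-invariant lattice $V_\Z\subset V_\Q$, and identify $(V,V_\Z)$ with $(\R^N,\Z^N)$, where $N=\dim V$. For $y=g\Gamma$ put $V_y=gV_\Z$. In the standard representation we simply write $y$ for this lattice.

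\begin{lemma}\label{lem:wedge}
For $V\in\cR$ there is a finite set $\cR(V)\subset\cR$ with the following property. For each non-zero decomposable $v\in\bigwedge^jV_\Z$, $1\leq j<\dim V$, there are $V'\in\cR(V)$ and $v'\in V'_\Z\setminus\{0\}$ such that $|gv|\gg_V|gv'|$ for all $g\in G$.
\end{lemma}

\begin{proof}
As $V$ is irreducible, $v$ is not fixed by $G$. So in a fixed decomposition of $\bigwedge^jV$ over $\Q$, it has a non-zero component in some non-trivial irreducible summand. The denominators of these components are bounded in terms of $V$.
\end{proof}

The next statement is a variant of Shah's basic lemma \cite[\S4]{Shah09} which uses no derivatives.

\begin{lemma}\label{lem:basic}
For $V\in\cR$ there is $\beta>0$ such that $\|a_tu(\cdot)v\|_K\gg_V e^{\beta t}|v|$ for all $v\in V$ and $t\geq0$.
\end{lemma}

\begin{proof}
Let $V^{\leq0}$ be the sum of the eigenspaces of $\{a_t\}$ which are not expanded as $t\to+\infty$. By compactness of the unit sphere, it is enough to show that $u(K)v\subset V^{\leq0}$ implies $v=0$.

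As $\mu$ vanishes on hyperplanes, there are $\xi_0,\ldots,\xi_{d+1}\in K$ such that any $d+1$ of the vectors $e_j=(-\xi_j,1)$ form a basis of $\R^{d+1}$. The stabilizer in $G$ of the last coordinate axis preserves $V^{\leq0}$. If $g\in G$ maps this axis to $\R e_j$, then $u(\xi_j)g$ belongs to the stabilizer. Hence $g^{-1}v\in V^{\leq0}$, and $ga_tg^{-1}v$ is bounded for $t\geq0$.

Choose a basis among the $e_j$. For each of its vectors $e_j$, the one-parameter group which scales $e_j$ by $e^{-dt/(d+1)}$ and the other basis vectors by $e^{t/(d+1)}$ is of the form $ga_tg^{-1}$ just considered. Every weight occurring in $v$ is thus non-positive on the generators of these $d+1$ commuting groups. The generators sum to zero, so all of them annihilate $v$. Consequently the Lie algebra $\mathfrak s$ of the stabilizer of $v$ contains every traceless matrix which is diagonal in one of our bases.

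Work in the basis $e_0,\ldots,e_d$. Then $\mathfrak s$ is the sum of the diagonal algebra and some root spaces. For $j\leq d$ it contains the traceless part of the projection onto $\R e_{d+1}$ along the span of $\{e_i:i\leq d,\ i\neq j\}$. All off-diagonal entries in the $j$-th column of this matrix are non-zero. So $\mathfrak s$ contains every root space, $v$ is fixed by $G$, and $v=0$.
\end{proof}

Finally we record a standard consequence of recurrence. Let $\fg=\operatorname{Lie}(G)$.

\begin{lemma}\label{lem:recurrence}
Let $F$ preserve a probability measure and let $\tau$ be a measurable function with $\inf\tau>0$. If $L$ is a measurable map to the subspaces of $\fg$ with $L\circ F=\Ad(a_\tau)L$, then almost surely $L$ is invariant under all $\Ad(a_t)$.
\end{lemma}

\begin{proof}
As $t\to\infty$, $\Ad(a_t)L$ converges to an invariant subspace. By Poincar\'e recurrence, $L$ is almost surely equal to this limit.
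\end{proof}

\section{Long cylinders}\label{sec:long}

\subsection{The shape of a typical cylinder}
Let $s_1(A)\geq\cdots\geq s_d(A)$ denote the singular values of $A$. Let $\chi$ be the top Lyapunov exponent of the products $A_{\omega|n}$ and $r$ its multiplicity. Let $E_n\subset\R^d$ be the span of $r$ longest principal axes of the image of the unit ball under $A_{\omega|n}$, chosen as a function of $\omega|n$. By Oseledets' theorem for the transposed matrices (see \cite[\S1]{Ruelle}), there is $c_0>0$ such that almost surely
\begin{equation}\label{eq:oseledets}
\operatorname{dist}(E_m,E_n)\ll_\omega e^{-c_0m}\qquad(n\geq m).
\end{equation}
We also need to know that these $r$ axes have comparable lengths, with an error slightly better than $e^{o(n)}$. Call $n\geq2$ \emph{irregular} for $\omega$ if
\[
s_r(A_{\omega|n})<s_1(A_{\omega|n})\exp(-n/\log^3n).
\]

\begin{lemma}\label{lem:regular}
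Almost surely the irregular integers have density zero.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:rate}
\EE\log\|A_{\omega|n}\|\leq n\chi+O(n/\log^5n).
\end{equation}
Choose a basis in which the $A_i$ are block triangular with irreducible diagonal blocks, and let $A_i'$ be their block diagonal parts. Put $Z_n=\log\|A'_{\omega|n}\|-n\chi$ and $\epsilon(n)=\frac1n\EE\max(Z_n,0)$. For products of independent matrices whose common law is finitely supported and generates an irreducible group, with top exponent $\chi'$, the variable $(\log\|\cdot\|-n\chi')/\sqrt n$ converges in law \cite[Thm.~4.11]{BQ2}. Each diagonal block has $\chi'\leq\chi$, so $\PP(Z_n>n^{2/3})\to0$.

Let $m=\lfloor\sqrt n\rfloor$. By submultiplicativity, for $j\leq n$ the variable $Z_j$ is at most $O(m)$ plus a sum of $\lfloor j/m\rfloor$ independent copies of $Z_m$, and $|Z_m|\ll m$. Hoeffding's inequality gives $c_1>0$ with
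\begin{equation}\label{eq:hoeffding}
\PP\big(Z_j>n\epsilon(m)+n^{4/5}\big)\ll\exp(-c_1n^{1/10})\qquad(j\leq n).
\end{equation}
Thus for large $n$
\begin{align*}
\epsilon(n)&\leq n^{-1/3}+\PP(Z_n>n^{2/3})\big(\epsilon(m)+n^{-1/5}\big)+O\big(\exp(-c_1n^{1/10})\big)\\
&\leq2^{-7}\epsilon(m)+n^{-1/5}.
\end{align*}
It follows that $\epsilon(n)\log^5n\leq\frac12\epsilon(m)\log^5m+1$ for large $n$, and hence $\epsilon(n)\ll\log^{-5}n$.

Each block of $A_{\omega|n}$ is a sum of $O(n^d)$ terms. Each term is a product of fewer than $d$ off-diagonal blocks of single matrices $A_i$, and of at most $d$ diagonal blocks of the matrices $A'_w$ for the subwords $w$ in between. Apply \eqref{eq:hoeffding} to all subwords of $\omega|n$. Outside a set of measure $O(n^2\exp(-c_1n^{1/10}))$ we obtain
\[
\log\|A_{\omega|n}\|\leq n\chi+d\big(n\epsilon(m)+n^{4/5}\big)+O(\log n).
\]
The left side is always $O(n)$, so \eqref{eq:rate} follows.

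By subadditivity, $\EE\log(s_1\cdots s_r)(A_{\omega|n})\geq nr\chi$. Since $s_1/s_r\leq s_1^r/(s_1\cdots s_r)$, \eqref{eq:rate} gives $\EE\log(s_1/s_r)(A_{\omega|n})\ll n/\log^5n$. By Markov's inequality, $n$ is irregular with probability $O(\log^{-2}n)$. The sum of $1/n$ over the irregular $n$ therefore has finite expectation, and Kronecker's lemma finishes the proof.
\end{proof}

\subsection{Rarity of long cylinders with bounded vectors}
For $t>0$ let $n(t)=n(t,\omega)$ be the least $n$ with $\|A_{\omega|n}\|\leq e^{-t}$, and abbreviate $\omega(t)=\omega|n(t)$. The cylinders $[\omega(t)]$ form a finite partition of $\Omega$. Let $\cF_t$ be the algebra it generates; these algebras increase with $t$. By \eqref{eq:tau},
\begin{equation}\label{eq:stopping}
n(t)\asymp t\quad(t\geq1),\qquad n(t)-n(t')\geq (t-t')/\tau_+-1\quad(t\geq t').
\end{equation}
The cylinder $[\omega(k)]$ has the natural size for time $k$. We compare it with the larger cylinder $[\omega(k')]$, where for integers $k\geq3$ we set
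\[
k'=k-k/\log^2k .
\]

\begin{definition}
Let $V\in\cR$ and $R\geq1$. The time $k$ is \emph{$(V,R)$-long} for $\omega$ if there is a non-zero $v\in V_{y_0}$ with $\|a_ku(\cdot)v\|_{\omega(k')}\leq R$.
\end{definition}

The following proposition is modelled on \cite[\S3]{SolanWieser}.

\begin{proposition}[Long cylinders are rare]\label{prop:long}
For all $V$ and $R$, almost surely the $(V,R)$-long times have density zero.
\end{proposition}

\begin{proof}
Implicit constants may depend on $V$ and $R$. Let $N=\dim V$ and write $u(x)=\exp\fu(x)$ on $V$. The map $x\mapsto\fu(x)$ is linear, and it is injective because $\fg$ is simple. Put $m=\lfloor\sqrt k\rfloor$ and choose a unit vector $x_m\in E_m$ as a function of $\omega|m$. Let $\cE_k$ be the event that the lattice $a_ku(\pi\omega)V_{y_0}$ contains a non-zero vector $v_*$ with
\begin{equation}\label{eq:nearlyfixed}
|v_*|\leq R,\qquad|\fu(x_m)v_*|\leq\exp(-k^{1/3}).
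\end{equation}

\emph{Step 1: almost surely only finitely many $\cE_k$ occur.}
Condition on $\omega|m=w$, so that $x_m$ is fixed. Since $\|\fu(x_m)\|\gg1$, there is a unit vector $e\in V$ with $|\langle e,v\rangle|\ll|\fu(x_m)v|$ for all $v\in V$. Put $\eta=\exp(-k^{1/3}/N)$, and let $b\in\SL(V)$ multiply $e$ by $\eta^{1-N}$ and $e^\perp$ by $\eta$. Then \eqref{eq:nearlyfixed} implies $|bv_*|\ll\eta$.

Consider $\psi(\xi)=b\,a_ku(\xi)g_0\in\SL(V)$. By Lemmas~\ref{lem:wedge}, \ref{lem:basic} and \ref{lem:poly}(a), there are $c,\beta>0$ such that every non-zero decomposable $v\in\bigwedge^jV_\Z$ with $1\leq j<N$ satisfies
\[
\|\psi(\cdot)v\|_w\gg\eta^Nc^me^{\beta k}.
\]
The right side tends to infinity with $k$. So Theorem~\ref{thm:KM} applies for large $k$ and gives $\PP(\cE_k)\ll\eta^\alpha$, which is summable.

\emph{Step 2: if \eqref{eq:oseledets} holds, $k$ is large and $(V,R)$-long, and $n=n(k)$ is not irregular, then $\cE_k$ occurs.}
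Write $\omega(k)=ww'$ with $w=\omega(k')$. By \eqref{eq:stopping}, $|w'|\gg k/\log^2k$. Let $P(\xi)=a_ku(\xi)v$, where $v\in V_{y_0}$ is non-zero and $\|P\|_w\leq R$. Put $v_*=P(\pi\omega)$ and $\delta=\exp(-\tau_-|w'|)$, and write $\pi\omega=f_{ww'}(\xi_0)$ with $\xi_0\in K$.

For $\xi\in K$ let $x=e^kA_{\omega|n}(\xi-\xi_0)$. Then $|x|\leq\diam K$, and by Lemma~\ref{lem:poly}(b)
\[
|(u(x)-1)v_*|=|P(f_wf_{w'}\xi)-P(f_wf_{w'}\xi_0)|\ll\delta .
\]
As $\fu(x)=\log u(x)$ is a polynomial in $u(x)-1$ without constant term, $|\fu(x)v_*|\ll\delta$. The vector $\fu(x)v_*$ is linear in $x$, and $K-K$ spans $\R^d$. Hence
\[
|\fu(e^kA_{\omega|n}\xi)v_*|\ll\delta|\xi|\qquad\text{for all }\xi\in\R^d .
\]
Since $n$ is not irregular, $e^ks_r(A_{\omega|n})\gg\exp(-n/\log^3n)$. For every unit vector $x\in E_n$ we conclude that
\[
|\fu(x)v_*|\ll\delta\exp(n/\log^3n)\ll e^{-\sqrt k}.
\]
By \eqref{eq:oseledets}, $x_m$ lies within $O_\omega(e^{-c_0m})$ of such a vector. This gives \eqref{eq:nearlyfixed} for large $k$.

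By \eqref{eq:stopping}, the map $k\mapsto n(k)$ has fibres of bounded size and $n(k)\ll k$. So by Lemma~\ref{lem:regular} the set of $k$ for which $n(k)$ is irregular has density zero, and the two steps prove the proposition.
\end{proof}

\section{The Short Cylinders Lemma}\label{sec:short}

The next lemma plays the role of the Short Intervals Lemma of \cite[\S4]{SolanWieser}. Its proof is simpler, because cylinders are nested.

\begin{lemma}[Short Cylinders]\label{lem:short}
Let $m,\theta\geq0$ and let $\cE_k\in\cF_{k+m}$ for $k\geq3$. Suppose that almost surely $\PP(\cE_k\mid\cF_{k'})\leq\theta$ for all $k$ outside a set of density zero. Then almost surely
\[
\limsup_{T\to\infty}\frac1T\#\{k\leq T:\omega\in\cE_k\}\leq\theta .
\]
\end{lemma}

\begin{proof}
The variables $\zeta_k=\mathbf 1_{\cE_k}-\PP(\cE_k\mid\cF_{k'})$ are bounded by $1$, and $\EE(\zeta_j\zeta_k)=0$ whenever $j+m\leq k'$. Hence $\frac1T\sum_{k\leq T}\zeta_k$ has second moment $O(\log^{-2}T)$. For each rational $\gamma>1$ this is summable along $T=\lfloor\gamma^j\rfloor$, so the averages tend to zero almost surely along that sequence. Letting $\gamma\to1$ and using boundedness, they tend to zero along all $T$.
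\end{proof}

\section{Quantitative non-divergence}\label{sec:nondiv}

For $\omega\in\Omega$ and $T>0$ let
\[
\nu_{\omega,T}=\frac1T\int_0^T\delta_{a_tu(\pi\omega)y_0}\de t .
\]

\begin{theorem}[Uniform non-divergence]\label{thm:nondiv}
For each $V\in\cR$ there are $C_V,\alpha_V>0$ such that the following holds for almost every $\omega$. Every weak$^*$ limit $\nu$ of $\nu_{\omega,T}$ as $T\to\infty$ is a probability measure, and
\begin{equation}\label{eq:nondiv}
\nu\big(\{y:\sys(bV_y)<\varepsilon\}\big)\leq C_V\varepsilon^{\alpha_V}
\end{equation}
for all $V\in\cR$, $b\in\SL(V)$ and $\varepsilon>0$.
\end{theorem}

\begin{proof}
Fix $V$, $b$ and $\varepsilon$. Choose $m$ such that $\|bu(x)b^{-1}\|\leq2$ on $V$ whenever $|x|\leq e^{-m}\diam K$. Let $\cE_k$ be the union of the atoms of $\cF_{k+m}$ on which the function
\[
\omega\mapsto\sys\big(b\,a_ku(\pi\omega)V_{y_0}\big)
\]
takes some value less than $\varepsilon$. This function is less than $2\varepsilon$ throughout $\cE_k$.

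By Lemma~\ref{lem:wedge} there is $R=R(V,b)$ with the following property. If $k$ is not $(V',R)$-long for any $V'\in\cR(V)$, then $\psi(\xi)=b\,a_ku(\xi)g_0$ and $w=\omega(k')$ satisfy the hypothesis of Theorem~\ref{thm:KM}. For such $k$ we have $\PP(\cE_k\mid\cF_{k'})\leq C(2\varepsilon)^\alpha$, where $C$ and $\alpha$ depend on $V$ but not on $b$. Proposition~\ref{prop:long} and Lemma~\ref{lem:short} show that almost surely
\[
\limsup_{T\to\infty}\frac1T\#\big\{k\leq T:\sys\big(b\,a_ku(\pi\omega)V_{y_0}\big)<\varepsilon\big\}\leq C(2\varepsilon)^\alpha .
\]
Apply this to $ba_s$ for $s\in[0,1]$ and integrate over $s$. By Fubini's theorem and Fatou's lemma, almost surely
\[
\limsup_{T\to\infty}\nu_{\omega,T}\big(\{y:\sys(bV_y)<\varepsilon\}\big)\leq C(2\varepsilon)^\alpha .
\]
Almost surely this holds simultaneously for all $V$, all rational $\varepsilon$, and all $b$ in a countable dense subgroup of $\SL(V)$. The standard representation with $b=1$ gives tightness, by Mahler's criterion. The sets in question are open, so the bounds pass to $\nu$. They extend to all $b$ and $\varepsilon$ by approximation.
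\end{proof}

\begin{definition}
The \emph{singular set} $\cS\subset X$ consists of those $y$ for which some lattice $V_y$, $V\in\cR$, contains an eigenvector of $\{a_t\}$. A probability measure $\nu$ on $X$ is \emph{tame} if $\nu(\cS)=0$ and $\int|\log\sys(y)|\de\nu(y)<\infty$.
\end{definition}

\begin{corollary}\label{cor:tame}
For almost every $\omega$, all weak$^*$ limits of $\nu_{\omega,T}$ are tame.
\end{corollary}

\begin{proof}
Integrability follows from \eqref{eq:nondiv} for the standard representation. Each $V\in\cR$ has finitely many $\{a_t\}$-eigenspaces, all of them proper. Given one of them and $\eta>0$, there is $b\in\SL(V)$ acting on it by the scalar $\eta$. By \eqref{eq:nondiv}, the set of $y$ such that $V_y$ has a non-zero vector of length less than $R$ in this eigenspace has measure at most $C_V(\eta R)^{\alpha_V}$. Let $\eta\to0$ and then $R\to\infty$.
\end{proof}

\section{Unipotent invariance}\label{sec:unipotent}

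\subsection{A Markov chain of shapes and lattices}
Let $\Omega^-$ be the space of left-infinite sequences of letters, and set
\[
Y=\Omega^-\times\{B\in\operatorname{Mat}_d(\R):\|B\|=1\}\times X .
\]
The matrix $B$, which may be singular, records the shape of a magnified cylinder. For $z=(\omega^-,B,y)\in Y$ and a word $w$ put
\begin{equation}\label{eq:chain}
t_w(B)=-\log\|BA_w\|,\qquad F_wz=\Big(\omega^-w,\ \frac{BA_w}{\|BA_w\|},\ a_{t_w(B)}\,u(Bf_w(0))\,y\Big).
\end{equation}
One checks that $F_{ww'}=F_{w'}\circ F_w$. Each $F_i$ is a homeomorphism of $Y$ onto the set $Y_i$ of points whose sequence ends with $i$. Therefore
\[
F(z,\omega)=(F_{\omega_1}z,\vartheta\omega)
\]
is a homeomorphism of $Y\times\Omega$. The functions
\[
\tau(z,\omega)=t_{\omega_1}(B)\in[\tau_-,\tau_+],\qquad q(z,\omega)=u(B\pi\omega)y\in X
\]
satisfy $q\circ F=a_\tau q$.

A probability measure $\lambda$ on $Y$ is \emph{stationary} if $\lambda=\sum_ip_i(F_i)_*\lambda$, or equivalently if $\lambda\times\PP$ is $F$-invariant. It is \emph{ergodic} if $\lambda\times\PP$ is. As usual, every stationary measure is an integral of ergodic ones. Let
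\[
\hat Y=\{(z,\omega,r):0\leq r<\tau(z,\omega)\}
\]
be the suspension of $F$, and let $\hat\lambda$ be the normalized restriction of $\lambda\times\PP\times\mathrm{Leb}$ to $\hat Y$. The map $\hat q(z,\omega,r)=a_rq(z,\omega)$ intertwines the suspension flow with $\{a_t\}$. So $\nu_\lambda=\hat q_*\hat\lambda$ is an $\{a_t\}$-invariant probability measure on $X$.

\begin{theorem}[Unipotent invariance]\label{thm:unipotent}
Let $\lambda$ be an ergodic stationary measure such that $\nu_\lambda$ is tame. Then $\nu_\lambda$ is invariant under a non-trivial one-parameter unipotent subgroup normalized by $\{a_t\}$.
\end{theorem}

We fix such a measure $\lambda$ for the rest of the section.

\subsection{Stable pairs}
For a row vector $\sigma\in\R^d$ let $u^-(\sigma)=\left(\begin{smallmatrix}1_d&0\\\sigma&1\end{smallmatrix}\right)$. The coordinates of a second point $\tilde z\in Y$ will carry a tilde.

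\begin{proposition}\label{prop:pairs}
There is a probability measure $\mathsf j$ on triples $(z,\tilde z,\omega)\in Y\times Y\times\Omega$ with the following properties. The laws of $(z,\omega)$ and of $(\tilde z,\omega)$ are bounded by a constant multiple of $\lambda\times\PP$. For $\mathsf j$-almost every triple there are $s\in[-\tau_+,\tau_+]$ and $\sigma\neq0$ such that
\begin{gather}
q(\tilde z,\omega)=a_su^-(\sigma)\,q(z,\omega),\label{eq:pairX}\\
\|(\tilde B-e^sB)A_{\omega|n}\|=o\big(\|BA_{\omega|n}\|\big)\qquad(n\to\infty).\label{eq:pairB}
\end{gather}
\end{proposition}

We use the Rokhlin--Sinai theorem in the form given by its proof in \cite[\S12]{Rokhlin}. Let $\varphi$ be an automorphism of a standard probability space, and let $\cQ_1,\cQ_2,\ldots$ be increasing partitions of finite entropy which together generate the $\sigma$-algebra. Then there are integers $0=m_1<m_2<\cdots$ such that for
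\begin{equation}\label{eq:RS}
\cA=\bigvee_{k\geq1}\ \bigvee_{n\geq m_k}\varphi^{-n}\cQ_k
\end{equation}
the factor $\bigcap_n\varphi^{-n}\cA$ has zero entropy. The use of this theorem to find asymptotic pairs is due to Blanchard, Host and Ruette \cite{BHR}.

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
First, $a_1$ has positive entropy with respect to $\nu_\lambda$. Otherwise the leafwise measures of $\nu_\lambda$ along $u(\R^d)$ are trivial \cite[Thm.~7.6]{EL}. There is then a conull set $X'$ such that $y\in X'$ and $u(x)y\in X'$ force $x=0$. By Fubini's theorem there are $z$ and $r<\tau_-$ such that $u(e^rB\pi\omega)a_ry\in X'$ for almost every $\omega$. So $B\pi\omega$ is almost surely constant, which contradicts non-degeneracy.

Let $\varphi$ be the time-one map of the suspension flow. For $\zeta=(z,\omega,r)$ put $\hat B(\zeta)=e^rB$. Let $w(\zeta)$ be the possibly empty word of letters of $\omega$ which are consumed in passing from $\zeta$ to $\varphi\zeta$. It takes finitely many values, and
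\begin{equation}\label{eq:Bhat}
\hat B(\varphi\zeta)=e\,\hat B(\zeta)A_{w(\zeta)},\qquad 1\leq\|\hat B\|\leq e^{\tau_+}.
\end{equation}
Using reduced bases, choose a Borel map $g:\hat Y\to G$ with $g\Gamma=\hat q$ and $\|g^{\pm1}\|\ll\sys(\hat q)^{-C}$ for some $C>0$. Then $\gamma(\zeta)=g(\varphi\zeta)^{-1}a_1g(\zeta)$ belongs to $\Gamma$, and $\log\|\gamma\|$ is integrable by tameness. The number of elements of $\Gamma$ of norm at most $R$ grows polynomially in $R$, so the partition defined by $\gamma$ has finite entropy.

We can therefore choose the partitions $\cQ_k$ so that $\cQ_1$ determines $w$ and $\gamma$, the function $\hat B$ varies by at most $1/k$ on each atom of $\cQ_k$, and $g$ varies by at most $1/k$ on each atom of $\cQ_k$ which meets $\{\|g\|\leq k\}$. Let $\cA$ be as in \eqref{eq:RS}. If $\hat q$ were $\cA$-measurable, then $\hat q=a_{-n}\hat q\circ\varphi^n$ would be $\varphi^{-n}\cA$-measurable for every $n$, and $\nu_\lambda$ would have zero entropy. Hence, under the relatively independent self-joining of $\hat\lambda$ over $\cA$, the event $\hat q(\zeta)\neq\hat q(\tilde\zeta)$ has positive probability. Condition on this event.

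Almost surely $\zeta$ and $\tilde\zeta$ lie in the same atom of $\cA$. In particular $w(\varphi^n\zeta)=w(\varphi^n\tilde\zeta)$ for all $n\geq0$, so $\zeta=(z,\omega,r)$ and $\tilde\zeta=(\tilde z,\omega,\tilde r)$ with the same $\omega$. Let $\mathsf j$ be the law of $(z,\tilde z,\omega)$ and put $s=r-\tilde r$. The bound on the marginals is clear.

The values of $\gamma$ also agree along the two forward orbits. So $\Delta=g(\tilde\zeta)g(\zeta)^{-1}$ satisfies
\[
a_n\Delta a_{-n}=g(\varphi^n\tilde\zeta)g(\varphi^n\zeta)^{-1}\qquad(n\geq0).
\]
By recurrence, $g(\varphi^n\zeta)$ is bounded along a subsequence. Along it the right side tends to the identity, by the choice of the $\cQ_k$. Comparing matrix blocks, we get $\Delta=u^-(\sigma')$, and $\sigma'\neq0$ by the conditioning. This gives \eqref{eq:pairX} with $\sigma=e^r\sigma'$.

Finally, $\hat B(\varphi^n\tilde\zeta)-\hat B(\varphi^n\zeta)\to0$. By \eqref{eq:Bhat} this is \eqref{eq:pairB} along a sequence of integers with bounded gaps, and \eqref{eq:tau} extends it to all integers.
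\end{proof}

\subsection{Leafwise measures}
The image of $B$ is $F$-invariant, so it is almost surely equal to a fixed non-zero subspace $W\subset\R^d$. Consider the abelian unipotent group
\[
H=\left\{\begin{pmatrix}1_d+M&x\\0&1\end{pmatrix}:\ x\in W,\ \ M\R^d\subset W\subset\ker M\right\}.
\]
The map $h\mapsto h-1$ identifies $H$ with a vector space, and we let $|h|$ be the Hilbert--Schmidt norm of $h-1$. Conjugation by $a_t$ sends $(M,x)$ to $(M,e^tx)$.

The group $H$ acts on $Y$ through the last coordinate. If $hy=y$ with $h\neq1$, then the lattice $y$ contains $(h-1)y$, and so has a non-zero vector in $\R^d\times\{0\}$. In that case $a_tu(\xi)y\in\cS$ for all $t$ and $\xi$. By tameness, the action is therefore free almost everywhere.

Let $\mathcal M$ be the space of non-zero Radon measures on $H$ modulo scalars, with the quotient of the weak$^*$ topology. It is Hausdorff and second countable. The group $H$ acts on it by translations, and $\{a_t\}$ acts on it continuously by conjugation. Let $\Phi:Y\to\mathcal M$ be the leafwise measures of $\lambda$ along $H$. We use the following standard facts; see \cite[\S6]{EL} and \cite[\S4]{BQ1}. There is a conull set $Y'\subset Y$ such that:
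\begin{enumerate}
\item[(L1)] If $z\in Y'$, $h\in H$ and $hz\in Y'$, then $\Phi(z)=h\cdot\Phi(hz)$.
\item[(L2)] For $z\in Y'$, the $\Phi(z)$-mass of $\{|h|\leq R\}$ grows at most polynomially in $R$.
\item[(L3)] A closed connected subgroup of $H$ which preserves the measures representing $\Phi(z)$ for almost every $z$ also preserves $\lambda$.
\end{enumerate}
The sets $Y_i$ are disjoint and $H$-invariant, so stationarity gives $(F_i)_*\lambda=p_i^{-1}\lambda|_{Y_i}$. When $B\R^d=W$ we have $u(Bf_i(0))\in H$, and thus $F_i(hz)=(a_tha_{-t})F_iz$ with $t=t_i(B)$. This $t$ is constant along $H$-orbits. By uniqueness of leafwise measures, we may shrink $Y'$ so that $B\R^d=W$ on $Y'$ and
\begin{equation}\label{eq:equivariance}
\Phi(F_wz)=a_{t_w(B)}\cdot\Phi(z)\qquad\text{for all }z\in Y'\text{ and all words }w .
\end{equation}

Let $\Sigma(z)<H$ be the stabilizer of $\Phi(z)\in\mathcal M$. It is a closed subgroup. By (L2) its elements preserve the measures representing $\Phi(z)$, since a multiplier other than $1$ would cause exponential growth. Put
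\[
\varrho(z)=\inf\{|h|:h\in\Sigma(z),\ h\neq1\}\in[0,\infty].
\]
By \eqref{eq:equivariance}, $\varrho(F_iz)\geq\varrho(z)$ almost surely. By invariance and ergodicity of $\lambda\times\PP$, the function $\varrho$ is almost surely equal to a constant $\varrho_0$. We may assume that $\varrho=\varrho_0$ on $Y'$.

\subsection{The drift}

\begin{proposition}\label{prop:drift}
We have $\varrho_0=0$.
\end{proposition}

\begin{proof}
Suppose that $\varrho_0>0$.

\emph{Step 1: choice of a stable pair.}
Let $\delta>0$. By Lusin's theorem there is a compact set $Y_0\subset Y'$ with $\lambda(Y_0)>1-\delta$ on which $\Phi$ is continuous. For $t\in\N$ let
\[
\Bad_t=\big\{(z,\omega):\ F_{\omega|n}z\notin Y_0\text{ for some }n\geq0\text{ with }|t_{\omega|n}(B)-t|\leq3\tau_+\big\}.
\]
Here $t_{\omega|n}(B)$ is the $n$-th Birkhoff sum of $\tau$. Applying $F^n$ to the part of $\Bad_t$ defined by a given $n$, we get
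\[
(\lambda\times\PP)(\Bad_t)\leq\int_{(Y\setminus Y_0)\times\Omega}\#\Big\{n:\Big|\sum_{j=1}^n\tau\circ F^{-j}-t\Big|\leq3\tau_+\Big\}\de(\lambda\times\PP)\ll\delta ,
\]
uniformly in $t$. Call $(z,\omega)$ \emph{$t$-good} if
\[
\PP\big(\{\omega':(z,\omega')\in\Bad_t\}\ \big|\ [\omega|\ell]\big)\leq\tfrac14\qquad\text{for all }\ell\geq0 .
\]
By Doob's maximal inequality, the pairs which are not $t$-good have measure $O(\delta)$. Membership in $\Bad_t$ depends on only finitely many letters of $\omega$, so a $t$-good pair is not in $\Bad_t$.

Fix $\delta$ so small that, for every $t$, both $(z,\omega)$ and $(\tilde z,\omega)$ are $t$-good with $\mathsf j$-probability at least $\frac12$. We can then fix a triple with $z,\tilde z\in Y'$ which satisfies \eqref{eq:pairX} and \eqref{eq:pairB}, and for which both pairs are $t$-good for infinitely many $t$. All limits below are taken along these $t$, and we pass to subsequences without comment. Implicit constants may depend on the triple. Goodness and the choice of $\kappa$ give the following selection rule.
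\begin{enumerate}
\item[($*$)] For each such $t$, each $\ell$ and each polynomial map $P$ of degree at most $2$, there is $\omega'\in[\omega|\ell]$ with $|P(\pi\omega')|\geq\kappa\|P\|_{\omega|\ell}$ such that neither $(z,\omega')$ nor $(\tilde z,\omega')$ lies in $\Bad_t$.
\end{enumerate}

\emph{Step 2: the displacement along another future.}
For $\xi\in\R^d$ put
\[
x=x(\xi)=B(\xi-\pi\omega),\qquad\tilde x=\tilde x(\xi)=\tilde B(\xi-\pi\omega),\qquad P(\xi)=(1-\sigma x)\tilde x-e^sx .
\]
These are polynomial maps of degree at most $2$ with values in $W$. By \eqref{eq:pairX}, the element $u(\tilde x)a_su^-(\sigma)u(-x)$ maps $u(B\xi)y$ to $u(\tilde B\xi)\tilde y$. If $\sigma x\neq1$, matrix multiplication gives
\[
u(\tilde x)a_su^-(\sigma)u(-x)=u\Big(\frac{P(\xi)}{1-\sigma x}\Big)\,a_s\begin{pmatrix}1_d+\frac{x\sigma}{1-\sigma x}&0\\\sigma&1-\sigma x\end{pmatrix}.
\]
For a word $w$ abbreviate $t_w=t_w(B)$ and $\tilde t_w=t_w(\tilde B)$. By \eqref{eq:chain}, the lattice of $F_w\tilde z$ is the image of the lattice of $F_wz$ under
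\begin{equation}\label{eq:displacement}
\Delta_w=u\Big(\frac{e^{\tilde t_w}P(\xi)}{1-\sigma x}\Big)\,a_{\tilde t_w+s-t_w}\begin{pmatrix}1_d+\frac{x\sigma}{1-\sigma x}&0\\e^{-t_w}\sigma&1-\sigma x\end{pmatrix},\qquad\xi=f_w(0)\in K_w .
\end{equation}

The \emph{$t$-prefix} of a sequence is its shortest initial word $w$ with $t_w\geq t$. It satisfies $t\leq t_w\leq t+\tau_+$. Suppose that for each $t$ we are given a $t$-prefix $w$, and that
\begin{equation}\label{eq:shapes}
\|(\tilde B-e^sB)A_w\|=o(e^{-t}).
\end{equation}
Then
\begin{equation}\label{eq:times}
\tilde t_w=t_w-s+o(1),\qquad\text{and so }|\tilde t_w-t|\leq3\tau_+\text{ for large }t .
\end{equation}
Moreover, the matrix coordinates of $F_wz$ and $F_w\tilde z$ differ by $o(1)$, and their sequences share the last $|w|\to\infty$ letters.

From now on $w$ denotes the $t$-prefix of $\omega$. It satisfies \eqref{eq:shapes} by \eqref{eq:pairB}. On $K_w$ we have $x=O(e^{-t})$ and $\tilde x-e^sx=o(e^{-t})$, and hence $P=o(e^{-t})$. So $\Delta_w\to1$.

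\emph{Step 3: choice of the second future.}
We claim that there are sequences $\omega'$, depending on $t$ and chosen by $(*)$, whose $t$-prefixes $w'$ satisfy \eqref{eq:shapes} and
\begin{equation}\label{eq:claim}
\Delta_{w'}\to h\in H,\qquad0<|h|<\varrho_0 .
\end{equation}

\emph{Case 1: $P$ does not vanish identically on $K$.}
Let $\delta_\ell=\|P\|_{\omega|\ell}$. By Lemma~\ref{lem:poly}(a), $\delta_{\ell+1}\geq c\delta_\ell>0$. Since $P=(\tilde x-e^sx)-(\sigma x)\tilde x$, \eqref{eq:pairB} gives $\delta_\ell=o(\|BA_{\omega|\ell}\|)$. Fix $\varepsilon>0$ with $e^{3\tau_+}\varepsilon<\varrho_0$, and let $\ell=\ell(t)$ be minimal with $e^t\delta_\ell\leq\varepsilon$. For large $t$ we have
\[
c\varepsilon\leq e^t\delta_\ell\leq\varepsilon,\qquad\text{and hence}\qquad\ell\to\infty,\quad e^t\|BA_{\omega|\ell}\|\to\infty .
\]
Choose $\omega'$ by $(*)$ for this $\ell$ and $P$. Its $t$-prefix has the form $w'=(\omega|\ell)w''$ with $|w''|\to\infty$. By Lemma~\ref{lem:poly}(b) for the word $\omega|\ell$, uniformly for $\xi_1,\xi_2\in K_{w'}$,
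\begin{equation}\label{eq:oscillation}
|P(\xi_1)-P(\xi_2)|\ll\delta_\ell\,e^{-\tau_-|w''|}=o(e^{-t}).
\end{equation}
On the other hand, with $x_j=x(\xi_j)$ and $\tilde x_j=\tilde x(\xi_j)$,
\[
P(\xi_1)-P(\xi_2)=(1-\sigma x_1)(\tilde x_1-\tilde x_2)-\big(\sigma(x_1-x_2)\big)\tilde x_2-e^s(x_1-x_2).
\]
Here $x_1-x_2=O(e^{-t})$ because $w'$ is a $t$-prefix, and $x_1,\tilde x_2\to0$ because $\ell\to\infty$. It follows that $(\tilde B-e^sB)(\xi_1-\xi_2)=o(e^{-t})$. The difference $\xi_1-\xi_2$ ranges over $A_{w'}(K-K)$, and $K-K$ spans $\R^d$. So $w'$ satisfies \eqref{eq:shapes}.

The last two factors of $\Delta_{w'}$ in \eqref{eq:displacement} now tend to the identity. By $(*)$ and \eqref{eq:oscillation},
\[
\kappa c\varepsilon-o(1)\leq e^t|P(f_{w'}(0))|\leq\varepsilon .
\]
Together with \eqref{eq:times}, this shows that the first factor converges to $u(x_\infty)$ for some $x_\infty\in W$ with $0<|x_\infty|\leq e^{3\tau_+}\varepsilon$. This is \eqref{eq:claim}.

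\emph{Case 2: $P$ vanishes on $K$.}
The equation $\sigma P=0$ can be rewritten as
\[
(1-\sigma x)(e^s+\sigma\tilde x)=e^s\qquad\text{on }K .
\]
By Lemma~\ref{lem:unit} the affine function $\sigma x$ is constant, that is, $\sigma B=0$. So $\sigma$ vanishes on $W$, and $P=\tilde x-e^sx$ is an affine map which vanishes on $K$. Hence $\tilde B=e^sB$, and comparing norms gives $s=0$. Condition \eqref{eq:shapes} is now trivial, and \eqref{eq:displacement} reads
\[
\Delta_{w'}=\begin{pmatrix}1_d+x\sigma&0\\e^{-t_{w'}}\sigma&1\end{pmatrix},\qquad x=x(f_{w'}(0)).
\]
The numbers $\|x(\cdot)\|_{\omega|\ell}$ are positive and tend to zero. Fix $\ell$, independent of $t$, with $\|x(\cdot)\|_{\omega|\ell}\,|\sigma|<\varrho_0$, and choose $\omega'$ by $(*)$ applied to the map $x(\cdot)$. Since $\diam K_{w'}\to0$, the vectors $x(f_{w'}(0))$ converge to some $x_\infty\in W$ with $0<|x_\infty||\sigma|<\varrho_0$. As $\sigma$ vanishes on $W$, the limit $h=\left(\begin{smallmatrix}1_d+x_\infty\sigma&0\\0&1\end{smallmatrix}\right)$ belongs to $H$. This proves \eqref{eq:claim}.

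\emph{Step 4: comparison of leafwise measures.}
None of the pairs $(z,\omega)$, $(\tilde z,\omega)$, $(z,\omega')$, $(\tilde z,\omega')$ lies in $\Bad_t$. By \eqref{eq:times}, the four points $F_wz$, $F_w\tilde z$, $F_{w'}z$, $F_{w'}\tilde z$ therefore lie in the compact set $Y_0$ for large $t$. By Steps 2 and 3 they converge to points of $Y_0$ of the form
\[
z_1,\qquad z_1,\qquad z_2,\qquad hz_2 ,
\]
respectively. Again by \eqref{eq:times}, the bounded sequences $t_{w'}-t_w$ and $\tilde t_{w'}-\tilde t_w$ have a common limit $r$. By \eqref{eq:equivariance},
\[
\Phi(F_{w'}z)=a_{t_{w'}-t_w}\cdot\Phi(F_wz),\qquad\Phi(F_{w'}\tilde z)=a_{\tilde t_{w'}-\tilde t_w}\cdot\Phi(F_w\tilde z).
\]
Continuity of $\Phi$ on $Y_0$ gives $\Phi(z_2)=a_r\cdot\Phi(z_1)=\Phi(hz_2)$. By (L1), $h\in\Sigma(z_2)$. Since $0<|h|<\varrho_0=\varrho(z_2)$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unipotent}]
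By Proposition~\ref{prop:drift} the closed subgroup $\Sigma(z)$ of the vector group $H$ is almost surely not discrete. So its identity component is non-trivial. By \eqref{eq:equivariance} and Lemma~\ref{lem:recurrence}, this component is almost surely normalized by $\{a_t\}$. It is then $F$-invariant, and hence equal to a fixed subgroup $H'$. By (L3), $\lambda$ is $H'$-invariant.

The group $H'$ commutes with $u(B\pi\omega)\in H$, is normalized by $\{a_t\}$, and does not affect $\tau$. It follows from the definition of $\nu_\lambda$ that $\nu_\lambda$ is $H'$-invariant. An eigenvector of $\Ad(a_1)$ in $\operatorname{Lie}(H')$ generates the required subgroup.
\end{proof}

\section{Avoiding singular sets and a proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proposition}\label{prop:haar}
Let $\nu$ be a probability measure on $X$ with $\nu(\cS)=0$. Suppose that $\nu$ is invariant under $\{a_t\}$ and under a non-trivial one-parameter unipotent subgroup $U'$ normalized by $\{a_t\}$. Then $\nu=m_X$.
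\end{proposition}

\begin{proof}
By Ratner's equidistribution theorem \cite{Ratner}, the $U'$-orbit of each $y=g\Gamma$ equidistributes in a closed orbit $L_yy$ of finite volume, where $L_y\supset U'$ is a closed connected subgroup. The Lie algebra of $g^{-1}L_yg$ is defined over $\Q$ \cite[Prop.~3.2]{Shah91}. Since $L_{a_ty}=a_tL_ya_{-t}$, Lemma~\ref{lem:recurrence} shows that $\{a_t\}$ normalizes $L_y$ for $\nu$-almost every $y$.

Suppose that $L_y\neq G$ for such a point. Let $v\in\bigwedge^{\dim L_y}\fg$ be a non-zero rational vector representing the Lie algebra of $g^{-1}L_yg$. Then $gv$ is an eigenvector of $\{a_t\}$, and $v$ is not fixed by $G$ because $\fg$ is simple. Projecting $v$ to a non-trivial irreducible summand and clearing denominators, we see that $y\in\cS$.

Thus the $U'$-orbit of $\nu$-almost every point equidistributes for $m_X$. As $\nu$ is $U'$-invariant, dominated convergence gives $\nu=m_X$.
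\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $z_0=(\omega^-,1_d,y_0)$ with $\omega^-$ arbitrary, and put $t_n=-\log\|A_{\omega|n}\|$. Then $t_n=\sum_{j<n}\tau(F^j(z_0,\omega))$ and
\begin{equation}\label{eq:orbit}
q\big(F^n(z_0,\omega)\big)=a_{t_n}u(\pi\omega)y_0 .
\end{equation}
We pass to stationary measures by the martingale argument of Breiman \cite{Breiman}; compare \cite[\S6]{SolanWieser}. For $\phi\in C_c(Y)$ and a non-empty word $w$, the bounded variables
\[
\phi(F_{\omega|j}z_0)\big(\mathbf 1_{[w]}(\vartheta^j\omega)-\PP([w])\big)
\]
are martingale differences when $j$ runs through a residue class modulo $|w|$. So their averages tend to zero almost surely. Using countably many $\phi$, we find that almost surely every weak$^*$ limit of
\[
\eta_n=\frac1n\sum_{j<n}\delta_{F^j(z_0,\omega)}
\]
has the form $\lambda\times\PP$. Fix $\omega$ with this property which also satisfies Theorem~\ref{thm:nondiv} and Corollary~\ref{cor:tame}.

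Let $\nu$ be a weak$^*$ limit of $\nu_{\omega,T}$. The $t_n$ have bounded gaps, so we may assume that $\nu=\lim_k\nu_{\omega,t_{n_k}}$ and that $\eta_{n_k}\to\lambda\times\PP$. The first two factors of $Y$ are compact, $u(B\pi\omega)$ is bounded, and $\tau_-\leq\tau\leq\tau_+$. Hence by \eqref{eq:orbit}, tightness of the measures $\nu_{\omega,T}$ implies tightness of the $\eta_n$. So $\lambda\times\PP$ is an $F$-invariant probability measure, and $\lambda$ is stationary. Integrating $\tau$ and the bounded continuous functions $\int_0^\tau\phi(a_rq)\de r$, $\phi\in C_c(X)$, against $\eta_{n_k}$ shows that $\nu=\nu_\lambda$.

Decompose $\lambda$ into ergodic stationary measures $\lambda'$. Then $\nu$ is an average of the measures $\nu_{\lambda'}$, with weights between $\tau_-/\tau_+$ and $\tau_+/\tau_-$. Since $\nu$ is tame, so is almost every $\nu_{\lambda'}$. By Theorem~\ref{thm:unipotent} and Proposition~\ref{prop:haar}, almost every $\nu_{\lambda'}$ equals $m_X$. Therefore $\nu=m_X$. As $\nu$ was an arbitrary limit, $u(\pi\omega)y_0$ is Birkhoff generic.
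\end{proof}

\section{Proof of the application}\label{sec:appl}

\begin{proof}[Proof of Theorem~\ref{thm:dioph}]
For $\varepsilon\in(0,1)$ let $X_\varepsilon\subset X$ be the set of lattices with a non-zero point in $[-\varepsilon,\varepsilon]^{d+1}$. It has non-empty interior and misses a neighbourhood of $\Z^{d+1}$, so $0<\mathcal D(\varepsilon)=m_X(X_\varepsilon)<1$. A lattice in $\partial X_\varepsilon$ has a point on the boundary of the cube, and therefore $m_X(\partial X_\varepsilon)=0$.

With $Q=e^{dt/(d+1)}$ we have
\[
a_tu(\xi)\Z^{d+1}=\big\{\big(Q^{1/d}(q\xi-p),\,q/Q\big):(p,q)\in\Z^d\times\Z\big\}.
\]
So \eqref{eq:dirichlet} is solvable exactly when this lattice lies in $X_\varepsilon$. If $u(\xi)\Z^{d+1}$ is Birkhoff generic, the set of such $t$ has density $\mathcal D(\varepsilon)$ for every $\varepsilon\in(0,1)$. This is the asserted limit, and by Theorem~\ref{thm:main} it holds for $\mu$-almost every $\xi$. Such a vector is not badly approximable because $\mathcal D(\varepsilon)>0$, and it is not Dirichlet improvable because $\mathcal D(\varepsilon)<1$.
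\end{proof}

\end{document}
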